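\documentclass{article}
\usepackage{amssymb,amsmath,amscd,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem*{ques}{Question}
\newtheorem*{remark}{Remark}
\newtheorem*{convent}{Conventions}
\newcommand{\br}{\mathbb{R}}
\newcommand{\bz}{\mathbb{Z}}
\newcommand{\bff}{\mathbb{F}_2}
\newcommand{\p}{\partial}
\newcommand{\eps}{\epsilon}
\newcommand{\cl}{\mathcal{L}}
\newcommand{\cp}{\mathcal{P}}
\newcommand{\cx}{\mathcal{X}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\wh}{\mathrm{wh}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\trf}{\mathrm{trf}}
\newcommand{\res}{\mathrm{res}}
\newcommand{\sgn}{\mathrm{sgn}}

\begin{document}

\title{Unstable homotopy invariance of the loop product\\ and of the diagonal}
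\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Cohen, Klein and Sullivan proved that a homotopy equivalence $f$ of closed oriented $n$-manifolds preserves the loop product. They did so by showing that it preserves the embedding $M\subset M\times M\times D^k$ when $k$ is large. We prove that $k=2$ always suffices and that this bound is optimal. For $n+2k\ge5$ we give the complete obstruction. If $n\geq 5$ and the fundamental group has unique square roots and finitely generated third homology, then $k=0$ works exactly when the Dennis trace of the Whitehead torsion of $f$ vanishes. In that case $f$ preserves the loop product and coproduct as maps of spaces, and it preserves the configuration space of two points. For the symmetric group $\Sigma_3$ there are simple homotopy equivalences for which even $k=1$ fails.
\end{abstract}

\section*{Introduction}

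Let $M$ be a closed oriented $n$-manifold with tangent bundle $\tau$ and free loop space $LM$. The loop product of Chas and Sullivan \cite{CS} comes from a map of spaces \cite{CJ}. Collapse onto a tubular neighborhood of the pairs of loops with a common base point, and then concatenate. This gives
$$\mu_M\colon (LM\times LM)_+\longrightarrow LM^{\tau}.$$
The loop coproduct \cite{GH,NS} has a similar origin. Reparametrize a loop so that time $t$ becomes time $\frac12$, and collapse onto the loops with $\gamma(0)=\gamma(\frac12)$. This gives
$$\lambda_M\colon \Sigma(LM_+)\longrightarrow (LM\times_MLM)^\tau/\mathcal H^\tau,$$
where $\mathcal H$ is the space of figure eights with a constant lobe.

Cohen, Klein and Sullivan \cite{CKS} proved that an oriented homotopy equivalence preserves the loop product, and hence the string bracket. Their argument compares the maps $\Sigma^k\mu_M$ for an unspecified large $k$. Other proofs were given in \cite{Crabb,GS}, and Bianchi \cite{Bi} has extended the result to a whole field theory of operations. The coproduct is not a homotopy invariant \cite{Naef}, but it is preserved by simple homotopy equivalences \cite{NS,KP}. All of these are statements about homology or spectra.

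\begin{ques}{\sl How many suspensions are needed, and which homotopy equivalences need none?}\end{ques}

For a homotopy equivalence $f\colon M_1\to M_2$, let $\wh(f)$ be its Whitehead torsion, and let
$$\tr\,\wh(f)\in\pi_1^s(LM_2,M_2)$$
be the topological Dennis trace of $\wh(f)$. A group has \emph{unique square roots} if $a^2=b^2$ implies $a=b$. It is equivalent to ask that no element other than $1$ be conjugate to its inverse, since $a^2=b^2$ says precisely that $b$ conjugates $ab^{-1}$ to its inverse. Groups of odd order, free abelian groups, free groups and torsion-free hyperbolic groups have this property.

\begin{theorem}\label{main}
Let $f\colon M_1\to M_2$ be a homotopy equivalence of closed oriented $n$-manifolds with fundamental group $\pi$. Assume one of the following.
\begin{enumerate}
\item $k=2$.
\item $k=1$, $n\ge3$, and $\pi$ has unique square roots.
\item $k=0$, $n\ge5$, $\pi$ has unique square roots, $H_3(\pi;\bz)$ is finitely generated, and $\tr\,\wh(f)=0$.
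\end{enumerate}
Then there is a fiber homotopy equivalence $\varphi\colon S(\tau_1\oplus\eps^k)\to S(\tau_2\oplus\eps^k)$ over $f$ for which the diagram of spaces
$$\begin{CD}
\Sigma^k(LM_1\times LM_1)_+ @>\Sigma^k\mu_{M_1}>> LM_1^{\tau_1\oplus\eps^k}\\
@V\Sigma^k(Lf\times Lf)VV @VV(Lf,\varphi)V\\
\Sigma^k(LM_2\times LM_2)_+ @>\Sigma^k\mu_{M_2}>> LM_2^{\tau_2\oplus\eps^k}
\end{CD}$$
commutes up to homotopy. In case (3) the corresponding diagram for $\lambda$ also commutes up to homotopy.
\end{theorem}

The Thom isomorphism turns case (1) into the theorem of \cite{CKS} for oriented manifolds. As there, the result is deduced from a statement about the diagonal $M\subset M\times M\times D^k$, and it is for that statement that our results are sharp. Theorem~\ref{config} gives the complete obstruction to preserving the diagonal. Theorem~\ref{trace} shows that the condition on $\wh(f)$ in case (3) is necessary as well as sufficient for this. Theorem~\ref{example} shows that $k=2$ cannot be lowered in general, even for simple homotopy equivalences.

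The case $k=0$ bears on the configuration space $F(M,2)$ of two distinct points. This space is not a homotopy invariant \cite{LS}, and it has been asked whether it is a simple homotopy invariant (see \cite{RS}). Corollary~\ref{cor} answers this affirmatively for the dimensions and groups in case (3). Invariance was known for $2$-connected manifolds by Levitt \cite{Lev}, and for simply connected manifolds by a 1989 theorem of Schultz. For the latter, and for recent results on more points in highly connected manifolds, see Idrissi \cite{Id}. For arbitrary $\pi$, Aouina and Klein \cite{AK} proved that the double suspension of $F(M,2)$ is a homotopy invariant.

Several ideas below come from earlier work. Klein \cite{Kl} used the equivariant Hopf invariant \cite{CR} of the stable collapse, modeled on the double point invariant of \cite{HQ}, to decide the \emph{existence} of a Poincar\'e embedding of the diagonal. Our obstruction is the corresponding invariant for \emph{uniqueness}. That a $C_2$-refinement of the trace should be a complete invariant is a suggestion of Klein and Naef \cite{KN}, recorded in \cite{NS}. Naef and Safronov \cite{NS} showed that $\tr\,\wh(f)$ obstructs preserving the diagonal, and we use their identification of it. A square root hypothesis already appears in Byun's theorem \cite{By} on Poincar\'e complexes glued from two manifolds, which is a relative of case (2). The symmetry argument of Section 3 is a dihedral version of the cyclic symmetry behind the cyclotomic trace \cite{BHM}. The example adapts Milnor's theorem \cite{Mi} that $\Sigma_3$ cannot act freely on a sphere.

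Section 1 states the results on the diagonal and derives Theorem~\ref{main} from them. Section 2 constructs the obstruction and proves that it is complete. Section 3 computes it, and Section 4 contains the example.

\begin{remark}
We do not settle the question, raised in \cite{CKS}, of the invariance of $F(M,q)$ for simply connected $M$ and $q\ge3$. Also, our example concerns $F(M,2)$ together with its boundary and its map to $M\times M$. It does not decide whether the bare homotopy type of $F(M,2)$ is a simple homotopy invariant for every $\pi$.
\end{remark}

\begin{convent}
Manifolds called $M$ or $M_i$ are smooth, closed, connected and oriented, and $f$ is smooth. We write $S^\beta$ for the fiberwise one point compactification of a vector bundle $\beta$. The regular representation of $C_2$ is $\rho=1\oplus\sgn$. Equivariant stable homotopy groups are the genuine ones \cite{LMS}, with restriction $\res$ and transfer $\trf$. Sections of a fiberwise pointed space are required to be trivial on the boundary of the base. We use fiberwise Atiyah duality \cite{CrJ} in the following form. If $B$ is a compact manifold, $E\to B$ is a fibration and $\beta$ is a bundle on $E$, then the spectrum of stable sections of the fiberwise Thom space of $\beta$ is $E^{\beta-\tau_B}$.
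\end{convent}

\section{The diagonal and its complement}

Let $\Delta_k\colon M\to M\times M\times D^k$ be the embedding $x\mapsto(x,x,0)$. Identify a closed tubular neighborhood of it with $D(\tau\oplus\eps^k)$, in such a way that the bundle projection is the first coordinate. Let $F_{D^k}(M,2)$ be the closure of its complement. For $k=0$ this is a model for $F(M,2)$.

\begin{definition}
A homotopy equivalence $f\colon M_1\to M_2$ is \emph{$k$-diagonal} if
$$f\times f\times1\colon M_1\times M_1\times D^k\to M_2\times M_2\times D^k$$
is homotopic, relative to the boundary and to $\Delta_k(M_1)$, to a map $h$ with two properties:
\begin{itemize}
\item $h$ carries $F_{D^k}(M_1,2)$ into $F_{D^k}(M_2,2)$;
\item on $D(\tau_1\oplus\eps^k)$, $h$ is the fiberwise cone on a fiber homotopy equivalence $\varphi\colon S(\tau_1\oplus\eps^k)\to S(\tau_2\oplus\eps^k)$ over $f$.
\end{itemize}
\end{definition}

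If $n+k\ge3$, such an $h$ restricts to a homotopy equivalence of the complements. Indeed, the restriction is an isomorphism on $\pi_1$ by general position, and on homology with any local coefficients by excision. So $h$ is an equivalence between the five-term diagrams of \cite[Theorem 2]{CKS}.

\begin{theorem}\label{config}
Let $f\colon M_1\to M_2$ be a homotopy equivalence. There are abelian groups $A_k$, homomorphisms $A_k\to A_{k+1}$, and compatible classes $o_k(f)\in A_k$ with the following properties.
\begin{enumerate}
\item If $n+2k\ge5$, then $f$ is $k$-diagonal if and only if $o_k(f)=0$.
\item $A_k=0$ for $k\ge2$. In particular, every homotopy equivalence is $2$-diagonal.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{trace}
Suppose that $\pi=\pi_1(M_2)$ has unique square roots. Then $o_1(f)=0$. If in addition $H_3(\pi;\bz)$ is finitely generated, then $o_0(f)=0$ if and only if $\tr\,\wh(f)=0$.
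\end{theorem}

\begin{theorem}\label{example}
For every $n\ge6$ with $n\equiv2\pmod4$, there is a simple homotopy equivalence of closed oriented $n$-manifolds with fundamental group $\Sigma_3$ that is neither $0$-diagonal nor $1$-diagonal.
\end{theorem}

\begin{corollary}\label{cor}
Let $n\ge5$, and suppose that $\pi$ has unique square roots and that $H_3(\pi;\bz)$ is finitely generated. Then simple homotopy equivalent closed oriented $n$-manifolds with fundamental group $\pi$ have homotopy equivalent configuration spaces of two points. If $\mathrm{Wh}(\pi)=0$, the word ``simple'' may be omitted.
\end{corollary}

The corollary is immediate from Theorems~\ref{config} and~\ref{trace}. We now assume these two theorems and prove the result of the introduction.

\begin{proof}[Proof of Theorem \ref{main}]
In each case $f$ is $k$-diagonal. Let $E_i\to M_i\times M_i$ be fibrations, and let $\Phi\colon E_1\to E_2$ cover $f\times f$. Lift the homotopy $f\times f\times1\simeq h$ to a homotopy from $\Phi\times1$ to a map $\tilde h$, stationary over the boundary and over the diagonal. Then $\tilde h$ commutes strictly with the maps that collapse the part of $E_i\times D^k$ lying over $F_{D^k}(M_i,2)$.

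Over the disk bundle, $E_i\times D^k$ is fiber homotopy equivalent to the pullback of $E_i|_\Delta$, relative to $E_i|_\Delta$. Under these equivalences $\tilde h$ is homotopic, over $h$ and relative to $E_1|_\Delta$, to the map given by $\Phi|_\Delta$ and the cone on $\varphi$. Hence the collapse maps
$$\Sigma^k(E_i)_+\longrightarrow(E_i|_\Delta)^{\tau_i\oplus\eps^k}$$
commute with $\Phi$ and $(\Phi,\varphi)$ up to homotopy. When $k=0$ the homotopy is stationary on $E_1|_\Delta$.

For the product, take $E_i=LM_i\times LM_i$ and note that $Lf$ commutes with concatenation. For the coproduct, take $E_i=LM_i$, mapped to $M_i\times M_i$ by evaluation at $0$ and $\frac12$. The map $Lf$ commutes with reparametrization. At $t=0$ and $t=1$ the reparametrized loops lie in $\mathcal H\subset E_1|_\Delta$, where the homotopy is stationary. So the homotopy descends to the quotients that define $\lambda$.
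\end{proof}

\section{The obstruction and the proof of Theorem \ref{config}}

From now on write $M=M_1$, $X=M_2$ and $\tau=\tau_2$.

\subsection{Kernels and polygons}

Embed $X$ in a Euclidean space with open tubular neighborhood $\cx$, and extend bundles on $X$ over $\cx$. Fix $\delta>0$ so small that $\cx$ contains the $\delta$-balls centered on $X$, and that $\{|p-p'|<\delta\}\subset X\times X$ deformation retracts to the diagonal.

Let $\cp$ be the space of paths in $\cx$, and let $\cp(p,p')$ consist of those from $p$ to $p'$. A path is \emph{short} if its diameter is less than $\delta$. Let $L$ be the free loop space of $\cx$, and let $L^0\subset L$ consist of the loops whose convex hull lies in $\cx$. Linear contraction to the barycenter is an $O(2)$-equivariant deformation retraction of $L^0$ to the constant loops.

\begin{definition}
Let $\beta$ be a vector bundle of rank $n+k$ on $\cp$. A \emph{kernel} of type $(\beta,k)$ is a continuous family of based maps
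$$a(x,y)\colon S^k\longrightarrow \cp(fx,fy)^\beta,\qquad (x,y)\in M\times M.$$
It is \emph{short} if all the paths that occur in it are short. It is \emph{local} if it is short and is supported in a fixed thin tubular neighborhood of the diagonal of $M$.
\end{definition}

Suspension replaces $(\beta,k)$ by $(\beta\oplus\eps,k+1)$. Every $\beta$ is isomorphic to a bundle pulled back from $\cx$ by evaluation at $0$. A short kernel can therefore be \emph{straightened}: the linear homotopy deforms it through short kernels, with the same support, to a kernel whose paths are segments.

Since $f$ is a homotopy equivalence, the space of triples $(x,y,\gamma)$ with $\gamma\in\cp(fx,fy)$ is equivalent to the diagonal. Atiyah duality then gives:
\begin{equation}\label{stable}
\text{\sl the inclusion of local kernels in all kernels is a stable equivalence.}
\end{equation}

Let $\sigma(p,p')\in\cp(p,p')^\tau$ be the collapse onto a thin tubular neighborhood of the diagonal of $X$, labeled by the segment from $p$ to $p'$. Our basic example is the short kernel
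$$s(x,y)=\sigma(fx,fy)$$
of type $(\tau,0)$. We want to know whether it can be made local without much suspension.

Divide the circle into $2m$ equal edges. Color the vertices alternately black and white, and orient each edge from black to white. Let $V$ and $E$ be the sets of vertices and edges. The color preserving symmetries form a dihedral group $G_m\subset O(2)$ of order $2m$. The reflection through a fixed black vertex $v_0$ generates $C_2=G_1\subset G_m$.

Embed $M$ in $\br^N$, and choose a bundle $\zeta$ on $X$ such that $f^*\zeta$ is the normal bundle. Let $u\colon S^N\to M^{f^*\zeta}$ be the collapse. Given a kernel $a$, apply $u$ at each vertex $v$, obtaining a point $x_v\in M$ and a vector in $\zeta$. Then apply $a(x_b,x_w)$ on each edge $b\to w$. The resulting paths form a loop, so we obtain a $G_m$-map
$$\langle a\rangle_m\colon S^{\br^N\otimes V}\wedge S^{\br^k\otimes E}\longrightarrow L^{\bigoplus_v\zeta_v\oplus\bigoplus_e\beta_e}.$$
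Let $\theta$ be the virtual $G_m$-bundle of rank zero obtained by subtracting the representation on the left from the bundle on the right. Let $\cl_m(\beta)$ be the cofiber of the map of Thom spectra $(L^0)^\theta\to L^\theta$. It is unchanged by suspension of the type.

If all paths in $a$ have diameter less than $\delta/m$, then $\langle a\rangle_m$ takes values over $L^0$. A path of kernels $a_t$ whose two ends have this property thus defines a class
$$[a_t]_m\in\pi_1^{G_m}\cl_m(\beta).$$

Now let $a$ be a short kernel. By \eqref{stable} there is a path $a_t$ from a local kernel to a suspension of $a$, and stably any two such paths can be deformed into one another. So
$$o(a)=[a_t]_1\in\pi_1^{C_2}\cl_1(\beta)$$
is well defined. It is unchanged by suspension and by homotopy through short kernels.

It is also natural in the bundle. Let $c\colon S^\beta\to S^{\beta'}$ be a fiber homotopy equivalence of bundles pulled back from $\cx$. Then $c\wedge c$ is a $C_2$-equivariant fiber homotopy equivalence. It induces an equivalence $\cl_1(\beta)\simeq\cl_1(\beta')$ that takes $o(a)$ to $o(c_*a)$.

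\begin{definition}
Put $A_k=\pi_1^{C_2}(\cl_1(\tau)\wedge S^{k\,\sgn})$. Let $o_k(f)$ be the image of $o(s)$ under the map induced by $S^0\subset S^{k\,\sgn}$.
\end{definition}

\begin{lemma}\label{cells}
The spectrum $\cl_m(\beta)$ is built from cells $(G_m/C)_+\wedge S^i$ with $i\ge0$ and $C$ a group of rotations. In particular $A_k\cong\pi_1\big((\cl_1(\tau)\wedge S^{k\,\sgn})_{hC_2}\big)$, and this vanishes for $k\ge2$.
\end{lemma}

\begin{proof}
If $H\le G_m$ contains a reflection, then $S^1/H$ is an interval, so $(L^0)^H\to L^H$ is an equivalence. Hence $(L,L^0)$ has a relative $G_m$-CW model whose isotropy groups consist of rotations. Such a group $C$ acts freely on $V$ and on $E$. At a point fixed by $C$, the fiber of $\theta$ is therefore a difference of free $\br[C]$-modules of the same rank. This proves the first claim.

For $m=1$ all cells are free, so the transfer from homotopy orbits to fixed points is an equivalence. The homotopy orbit spectrum is $(k-1)$-connected.
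\end{proof}

\subsection{Desuspending the collapse}

Fix $k$ with $n+2k\ge5$. Put $\xi=\tau\oplus\eps^k$, and let $r=n+k\ge3$ be its rank. Let $B=M\times M\times D^k$, and let $U\subset B$ be a thin tubular neighborhood of the diagonal.

Let $Z\to B$ be the fiberwise Thom space with fibers $\cp(fx,fy)^\xi$. Its sections are the kernels of type $(\xi,k)$. Let $Z^0\to U$ be the sphere bundle $S^\xi$, included in $Z$ by means of segments. Extension by the base point gives a map of section spaces $\Gamma(Z^0)\to\Gamma(Z)$. Let $s_k\in\Gamma(Z)$ be the $k$-fold suspension of $s$.

\begin{proposition}\label{desuspend}
The section $s_k$ is homotopic to a section in $\Gamma(Z^0)$ if and only if $o_k(f)=0$.
\end{proposition}

\begin{proof}
Take $j$ large. For a based space $T$, let $\sC T$ be the space of configurations of at most two little $j$-cubes labeled in $T$. The configurations with at most one cube form a subspace equivalent to $T$, with quotient
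$$\sD T=\mathcal C_j(2)_+\wedge_{C_2}(T\wedge T).$$
If $T$ is $(r-1)$-connected, then $\sC T\to\Omega^j\Sigma^jT$ is $(3r-1)$-connected by the approximation theorem \cite{May}. The map from $T$ to the homotopy fiber of $\sC T\to\sD T$ is $(3r-2)$-connected by the Blakers--Massey theorem.

Apply these constructions fiberwise and take sections:
$$\begin{CD}
\Gamma(Z^0)@>>>\Gamma(\sC Z^0)@>>>\Gamma(\sD Z^0)\\
@VVV@VVV@VVV\\
\Gamma(Z)@>>>\Gamma(\sC Z)@>>>\Gamma(\sD Z).
\end{CD}$$
The base has dimension $2n+k$. So in each row, the map from the first term to the homotopy fiber of the second map is $(n+2k-2)$-connected, and hence bijective on $\pi_0$. By \eqref{stable}, the middle vertical map is bijective on $\pi_0$ as well.

Choose a path $\omega$ in $\Gamma(\sC Z)$ from a point of $\Gamma(\sC Z^0)$ to $s_k$. Its image in $\Gamma(\sD Z)$ ends at the base point, and so defines
$$\chi\in\pi_1\big(\Gamma(\sD Z),\Gamma(\sD Z^0)\big).$$
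Suppose $\chi$ is trivial. Then the initial point of $\omega$ lifts to a point of the homotopy fiber of the top row, which is joined to $s_k$ in the homotopy fiber of the bottom row. Hence $s_k$ is homotopic into $\Gamma(Z^0)$. Conversely, if $s_k$ is homotopic into $\Gamma(Z^0)$, we can choose $\omega$ with at most one cube throughout, and then $\chi$ is trivial. It remains to identify $\chi$ with $o_k(f)$.

The fibers of $\sD Z$ and $\sD Z^0$ are $(2r-1)$-connected, so by Freudenthal's theorem the relative $\pi_1$ above may be computed stably. The space of points $(x,y)\in M\times M$ with two paths from $fx$ to $fy$ is $C_2$-equivalent to $L$, and under this equivalence $U$ corresponds to $L^0$. Atiyah duality therefore identifies the relative $\pi_1$ with $\pi_1((\cl_1(\tau)\wedge S^{k\,\sgn})_{hC_2})$.

The transfer carries this group isomorphically to $A_k$, by Lemma~\ref{cells}. It is induced by the map
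$$\sD T\longrightarrow\big(\Omega^{j\rho}\Sigma^{j\rho}(T\wedge T)\big)^{C_2}$$
which, for a pair of cubes $c_1,c_2$, collapses $S^{j\rho}$ onto the free orbit of cubes $c_1\times c_2\sqcup c_2\times c_1$.

On the other hand, $\omega$ determines a path of kernels $a_t$ from a local kernel to a suspension of $s$. The class $o_k(f)$ is represented by the maps $\langle a_t\rangle_1$, restricted to the diagonal $S^k\subset S^{k\rho}$. After this restriction both edges are evaluated at the same point of $B$, so the map is supported on the disjoint cubes $c_i\times c_{i'}$ of a single configuration. Its stable class is thus a sum of two terms.

The term with $i\ne i'$ is the transfer of $\chi$. In the term with $i=i'$, both edges carry the same path, so this term comes from the pair $(L^{C_2},(L^0)^{C_2})$. It vanishes because the inclusion $(L^0)^{C_2}\subset L^{C_2}$ is an equivalence. Hence $\chi$ corresponds to $o_k(f)$.
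\end{proof}

\subsection{From the collapse to the complement}

Put $B'=X\times X\times D^k$. Let $D=D(\xi)\subset B'$ be the tubular neighborhood of the diagonal, and let $F'$ be the closure of its complement. Up to homotopy, $s_k$ is the pullback along $f\times f\times1$ of the collapse $\sigma_k$ onto $D$. Together with Lemma~\ref{cells} and Proposition~\ref{desuspend}, the next result proves Theorem~\ref{config}.

\begin{proposition}
The section $s_k$ is homotopic to a section in $\Gamma(Z^0)$ if and only if $f$ is $k$-diagonal.
\end{proposition}

\begin{proof}
Suppose $f$ is $k$-diagonal. Transport $\sigma_k\circ h$ back along the homotopy $f\times f\times1\simeq h$. This gives a section homotopic to $s_k$ and supported in $U$. Its paths form a family over $U$ which is constant on the diagonal. This family can therefore be deformed to the family of segments, so $s_k$ is homotopic into $\Gamma(Z^0)$. We prove the converse in five steps.

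\medskip\noindent\emph{Step 1: a cobordism.}
Deform $f\times f\times1$, relative to the boundary and without changing the first coordinate, to a map $g$ transverse to the diagonal. Let $P$ be the preimage of the diagonal. We may arrange that $T_1=g^{-1}(D)$ is a tubular neighborhood of $P$, and that $g$ is a bundle map on it.

Append this deformation to the given homotopy of sections. We obtain a homotopy $H\colon B\times I\to B'$ from $f\times f\times1$ to $g$, whose first coordinate is $p(x,y,z,t)=f(x)$. We also obtain a section of the Thom space pulled back along $H$. It lies in $\Gamma(Z^0)$ at time $0$ and equals $\sigma_k\circ g$ at time $1$.

Make this section transverse to zero, keeping these properties. Its zero set is a compact oriented manifold $W^{n+1}\subset B\times I$ with
$$\p W=Q\sqcup P,\qquad Q\subset\operatorname{int}U\times0.$$
It carries the following \emph{structure}:
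\begin{itemize}
\item an isomorphism of its normal bundle with $p^*\xi$;
\item for each $w\in W$, a path $\omega_w$ from the first to the second coordinate of $H(w)$, which is constant for $w\in P$ and is a segment for $w\in Q$.
\end{itemize}
The first projection $P\to M$ has degree $\pm\deg f=\pm1$. Hence $Q\to M$ also has degree $\pm1$.

\medskip\noindent\emph{Step 2: ambient surgery} (compare \cite{Hae}).
We arrange that $Q\to M$ is $(2-k)$-connected and that $W\to M$ is $(3-k)$-connected. The condition on $Q$ is imposed only for $k\le1$, and the condition on $W$ only for $k\le2$.

The paths $\omega_w$ lift $W$ to the space of points of $B\times I$ equipped with such a path. The first projection from this space to $M$ is an equivalence. Let $S^i\subset\operatorname{int}W$, with $i\le2-k$, be a sphere that is null-homotopic in $M$. It then bounds a disk in $B\times I$ over which the paths extend. Trivializing $p^*\xi$ over the disk frames the normal bundle of $W$ along $S^i$. Since $i+1<r$, we may take the disk to be embedded, to meet $W$ only in $S^i$, and to leave $W$ along the first vector of the frame.

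Put $d=\dim W$. The obstruction to extending the other $r-1$ vectors to a normal frame on the disk lies in $\pi_i$ of the Stiefel manifold $V_{r-1}(\br^{d+r-i-1})$. This manifold is $(d-i-1)$-connected, and $n+2k\ge5$ gives $d\ge2i+2$. So the frame extends. Thickening the disk in the complementary directions gives an embedded handle. Both the surgery along this handle and its trace inherit a structure.

The same construction applies to $Q\subset\operatorname{int}U$ for $i\le1-k$, with segments as the paths. We do these surgeries first and attach their traces to $W$ at time $0$.

Because $d\ge2i+2$, each surgery kills the chosen class without introducing new ones in degrees at most $i$. Finitely many surgeries suffice, as in the usual procedure below the middle dimension. The required surjectivity on homotopy groups follows from the Hurewicz theorem, because $Q\to M$ has degree $\pm1$.

\medskip\noindent\emph{Step 3: cohomology.}
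We claim that, for any local coefficients pulled back from $M$,
\begin{equation}\label{vanish}
H^i(U,Q)=0\ \text{ for } i\ge r,\qquad H^i(W\cup_QU,P)=0\ \text{ for } i\ge r-1.
\end{equation}
Let $K_l=\ker(H_l(Q)\to H_l(M))$. Since $Q\to M$ has degree $\pm1$, the map $H^i(U)\to H^i(Q)$ is split injective, and Poincar\'e duality identifies a complement of its image with $K_{n-i}$. By Step 2, $K_l=0$ for $l\le1-k$. This gives the first claim.

Step 2 also shows that $H_l(W)\to H_l(M)$ is an isomorphism for $l\le2-k$. In this range, therefore, $H_l(W,Q)=0$ and $K_l$ is the image of $H_{l+1}(W,Q)$. By the duality $H^i(W,P)\cong H_{n+1-i}(W,Q)$, the map
$$H^i(W,P)\oplus H^i(U)\longrightarrow H^i(Q)$$
is surjective for $i\ge r-2$ and injective for $i\ge r-1$. The second claim follows from the Mayer--Vietoris sequence.

\medskip\noindent\emph{Step 4: the map near $W$.}
Let $T$ be a tubular neighborhood of $W$ that meets time $1$ in $T_1$ and meets time $0$ in $T_0\subset\operatorname{int}U$. The structure gives a section $\psi$ of $p^*D(\xi)$ over $T$. It vanishes exactly on $W$, has length one on the sphere bundle of $T$, and satisfies $(p,\psi)=g$ on $T_1$. By the first half of \eqref{vanish}, $\psi$ extends over $U\times0$ with length one outside $T_0$. Put
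$$A'=B\times1\ \cup\ \p B\times I,\qquad A=A'\cup T\cup(U\times0).$$
Define $H'\colon A\to B'$ to be $H$ on $A'$ and $(p,\psi)$ on $T\cup(U\times0)$.

The maps $H|_A$ and $H'$ are homotopic relative to $A'$. It is enough to give the homotopy on $W\cup(U\times0)$, since $A$ deformation retracts to the union of this set with $A'$. There, run the second coordinate back along $\omega_w$ or the segment, retracted to $X$, and shrink the $D^k$ coordinate to zero. Then move out along $t\psi$. By homotopy extension, $H'$ extends to a map $B\times I\to B'$ homotopic to $H$.

\medskip\noindent\emph{Step 5: the complement.}
Let $C$ be the closure of $(B\times I)-T$. Then $H'$ maps $C\cap A$ into $F'$. The pair $(B',F')$ is $(r-1)$-connected, so the obstructions to compressing $H'|_C$ into $F'$ relative to $C\cap A$ lie in the groups
$$H^i(C,C\cap A)\cong H^i(B\times I,A)\cong H^{i-1}(A,A')\cong H^{i-1}(W\cup_QU,P),\qquad i\ge r,$$
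with coefficients $\pi_i(B',F')$. On $W\cup_QU$ these coefficients are pulled back from $M$, since there $H$ is homotopic into the diagonal. The groups vanish by \eqref{vanish}, so the compression exists.

Let $h$ be the resulting map at time $0$. It carries $F_{D^k}(M,2)$ into $F'$, and it equals $(p,\psi)$ on $U$. The restriction $\varphi$ of $h$ to $\p U$ is a map of sphere bundles over $f$. Its degree on a fiber counts the zeros of $\psi$ in the corresponding disk, and so equals $\pm\deg(Q\to M)=\pm1$. Hence $\varphi$ is a fiber homotopy equivalence.

Finally, deform $h|_U$ linearly, relative to $\p U$, to the cone on $\varphi$. On the diagonal, the whole homotopy from $f\times f\times1$ now consists of the path $t\psi$ followed by its reverse. It can therefore be made stationary there.
\end{proof}

\section{Dihedral symmetry and the proof of Theorem \ref{trace}}

\subsection{The underlying class}

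We first recall the result of Naef and Safronov that we need. The collapse onto the diagonal of a closed manifold $M$ is a duality pairing for the constant parametrized sphere spectrum on $M$. Restricting it to the diagonal and pairing with the fundamental class gives a point of $\Omega^\infty\Sigma^\infty_+LM$. This point has a preferred lift to the constant loops, given by the Euler class.

Duality data are unique up to contractible choice, so $f$ identifies the points associated with $M$ and $X$. The two lifts then differ by an element of $\pi_1^s(LX,X)$. By \cite[Theorem B]{NS}, each lift is the Dennis trace of the lift of the $A$-theory Euler characteristic defined by a triangulation. Consequently their difference is $\pm\tr\,\wh(f)$.

\begin{lemma}\label{dennis}
The nonequivariant class $\res\,o_0(f)$ vanishes if and only if $\tr\,\wh(f)=0$.
\end{lemma}

\begin{proof}
Let $a_t$ be a path from a local kernel to a suspension of $s$. After straightening, $a_0$ is the suspended collapse $\sigma_M$ onto the diagonal of $M$, followed by a map of sphere bundles $\varphi$. Restriction to a slice $\{x\}\times M$ shows that $\varphi$ has degree $\pm\deg f=\pm1$. Thus $(\varphi,a_t)$ is an identification of the duality pairings of $M$ and $X$.

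Pair $a_t(x,x)$ with the fundamental class of $M$. This gives a path in $\Omega^\infty\Sigma^\infty_+L$ whose ends lie over the constant loops. At $t=1$, replacing the fundamental class of $M$ by that of $X$ adds a path over the constant loops, which does not affect the relative class. So this path represents the difference of the two lifts.

For kernels $a$ and $b$, let $\langle a,b\rangle$ be defined like $\langle a\rangle_1$, but with $a$ on one edge and $b$ on the other. Deforming the diagonal of a square to its boundary gives
$$\res\,o_0(f)=[\langle a_t,a_t\rangle]=[\langle a_t,a_0\rangle]+[\langle a_1,a_t\rangle].$$
The collapse for $M\times M$ followed by $\sigma_M$ is the collapse for the diagonal $M$. So the first term is the path of the previous paragraph, up to an isomorphism induced by $\varphi$.

In the second term, the edge carrying $a_1$ depends only on $fx$ and $fy$, which are the end points of the path on the other edge. Hence this term comes from the relative stable homotopy of a Thom spectrum over the pair
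$$(\text{paths with ends in }X,\ \text{short paths with ends in }X).$$
Both spaces are equivalent to $X$, so the second term is zero.
\end{proof}

\subsection{The contractible loops}

Let $L_1\subset L$ be the component of contractible loops. It contains $L^0$. The decomposition $L=L_1\sqcup(L-L_1)$ gives splittings
$$\cl_m=\cl_m'\vee\cl_m'',\qquad A_k=A_k'\oplus A_k'',\qquad o_k(f)=o_k'+o_k''.$$
The split fibration $L_1\to\cx$ shows that
$$H_1(L_1,L^0)\cong\pi_2(X)_\pi,$$
the group of coinvariants. Since $(L_1,L^0)$ is $0$-connected and $\theta$ is oriented, this is also the nonequivariant group $\pi_1\cl_m'$.

\begin{proposition}\label{divisible}
If $\pi$ has no element of order two, then $o_0'$ is divisible in $A_0'$ by every power of two.
\end{proposition}

The proposition follows from two lemmas. The first lifts the obstruction to $G_m$, and the second shows that every class that lifts is divisible by $m$.

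\begin{lemma}\label{lift}
For every $m$ there is a splitting-preserving equivalence of $C_2$-spectra $\cl_m(\tau)\simeq\cl_1(\tau)$ under which $o_0(f)$ is the restriction of a class in $\pi_1^{G_m}\cl_m(\tau)$.
\end{lemma}

\begin{proof}
The reflection through $v_0$ interchanges two arcs of $m$ edges each. Given a kernel $a$ of type $(\beta,k)$, apply the formula for $\langle a\rangle_m$ to one of these arcs, using $u$ only at its $m-1$ interior vertices. The result is a kernel $a^{(m)}$ of type $(\beta^{(m)},mk+(m-1)N)$. Here $\beta^{(m)}$ is the sum of the bundles $\beta_e$ and $\zeta_v$ over the edges and interior vertices of the arc. By construction,
$$\cl_m(\beta)=\cl_1(\beta^{(m)}),\qquad \langle a\rangle_m=\langle a^{(m)}\rangle_1$$
as $C_2$-spectra and $C_2$-maps.

Choose a path $a_t$ from a local kernel to a suspension of $s$. Shrink the supports of $\sigma$ and $a_0$ until the paths at both ends have diameter less than $\delta/m$ and $a_0^{(m)}$ is local. Then
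$$\res^{G_m}_{C_2}[a_t]_m=[a_t^{(m)}]_1=o(s^{(m)}).$$
It remains to compare $s^{(m)}$ with $s$.

The kernel $s^{(m)}(x,y)$ depends only on $fx$ and $fy$. It is thus pulled back from a short kernel $\kappa$ on $X\times X$, supported near the diagonal. Put $k'=(m-1)N$. After straightening and rescaling, $\kappa$ is the $k'$-fold suspension of $\sigma$, followed by a map of sphere bundles
$$c\colon S^{\tau\oplus\eps^{k'}}\longrightarrow S^{\beta^{(m)}}$$
over $X$. So $s^{(m)}$ is homotopic through short kernels to $c_*\Sigma^{k'}s$.

We compute the degree of $c$ over a regular value $p$ of $f$. The preimage of zero consists of the sequences $x_1,\dots,x_{m-1}$ in $M$ with $f(x_i)=p$ for all $i$. The defining equations are triangular, and up to a global sign the local degree is the product of the signs of $df$ at the $x_i$. So $c$ has degree $\pm(\deg f)^{m-1}=\pm1$, and it is a fiber homotopy equivalence. The induced equivalence $\cl_1(\tau)\simeq\cl_1(\tau^{(m)})$ takes $o(s)$ to $o(s^{(m)})$.
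\end{proof}

\begin{lemma}
Suppose that $\pi$ has no element of order two and that $m$ is a power of two. Then the image of $\res\colon\pi_1^{G_m}\cl_m'\to\pi_1^{C_2}\cl_m'$ consists of multiples of $m$.
\end{lemma}

\begin{proof}
Let $C\le G_m$ be a group of rotations. A loop in $L_1^C$ is a contractible $|C|$-fold iterate. By the hypothesis on $\pi$, it is the iterate of a contractible loop. So $L_1^C\cong L_1$ is connected, and the cells of $\cl_m'$ in Lemma~\ref{cells} can be chosen with $i\ge1$.

The group $\pi_0^C(S^0)$ is generated by transfers of $1$, and $\pi_i^C(S^0)=0$ for $i<0$. It follows that $\pi_1^{G_m}\cl_m'$ is generated by classes $\trf_C^{G_m}(y)$. Here $C$ is a group of rotations, and $y$ is represented by a path in $L_1^C$ with ends in $L^0$.

Let $\bar y\in H_1(L_1,L^0)$ be the underlying class of $y$. The inclusion $L_1^C\subset L_1$ is the $|C|$-fold iteration map, which induces multiplication by $|C|$ on $\pi_1(\Omega X)=\pi_2(X)$. So $\bar y$ is divisible by $|C|$.

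The reflection acts freely on $G_m/C$. There are $m/|C|$ orbits, and they are represented by rotations. A rotation is homotopic to the identity of $(L_1,L^0)$. It also preserves the orientation of $\theta$: each of $V$ and $E$ is the union of two free orbits of the rotation group, so it is permuted evenly. The double coset formula now gives
$$\res^{G_m}_{C_2}\,\trf_C^{G_m}(y)=\frac m{|C|}\,\trf_1^{C_2}(\bar y),$$
which is a multiple of $m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{trace}]
No element of $\pi$ other than $1$ is conjugate to its inverse. So $\pi$ has no element of order two, and $C_2$ permutes the components of $L-L_1$ freely. In particular, restriction to the trivial group is injective on $A_k''$ for every $k$.

The spectrum $\cl_1'$ has free cells of dimension at least one, so $A_1'=0$. The inclusion $S^0\to S^{\sgn}$ is nonequivariantly null, so $\res\,o_1(f)=0$. Hence $o_1(f)=0$.

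If $o_0(f)=0$, then $\tr\,\wh(f)=0$ by Lemma~\ref{dennis}. Conversely, suppose that $\tr\,\wh(f)=0$. Then $\res\,o_0(f)=0$, so $o_0''=0$ and $\res\,o_0'=0$.

The transfer $\pi_2(X)_\pi\to A_0'$ is onto. On its image $\trf\circ\res$ is multiplication by two, so $2o_0'=0$. Hopf's exact sequence
$$H_3(\pi)\longrightarrow\pi_2(X)_\pi\longrightarrow H_2(X)$$
shows that $A_0'$ is finitely generated. By Proposition~\ref{divisible}, $o_0'$ is divisible by every power of two. In a finitely generated abelian group, such an element is zero if it is killed by two.
\end{proof}

\section{Swan complexes and the proof of Theorem \ref{example}}

Let $\pi=\Sigma_3$, and let $d=n+1\ge7$, so that $d\equiv3\pmod4$. Swan \cite{Sw} constructed a free action of $\pi$ on a finite complex homotopy equivalent to $S^3$. Taking joins gives a finite oriented Poincar\'e complex $Y$ with $\pi_1Y=\pi$ and $\tilde Y\simeq S^d$.

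The Spivak fibration of $Y$ has a vector bundle reduction \cite{MTW}. Indeed, the obstruction in $[Y,B(G/O)]$ is detected by transfer on the covers belonging to Sylow subgroups, and these covers are homotopy equivalent to lens spaces. The following decomposition is standard (compare \cite{Jo}).

\begin{lemma}\label{patch}
There are compact oriented smooth $d$-manifolds $V_1,V_2$ with connected boundaries $M_1,M_2$, and a simple homotopy equivalence $f\colon M_1\to M_2$, such that $Y\simeq V_1\cup_fV_2$. All these spaces have fundamental group $\pi$.
\end{lemma}

\begin{proof}
Choose a degree one normal map $V\to Y$, and make it $3$-connected by surgery. By duality, $H^i(Y,V)=0$ for $i\ge d-1$ and all local coefficients. So, up to homotopy, $Y$ is obtained from $V$ by attaching finitely many cells of dimension at most $d-2$ \cite{Wf}.

Let $V_2$ be a regular neighborhood of a $2$-skeleton of $V$, let $M_2=\p V_2$, and let $V'=V-\operatorname{int}V_2$. The inclusion $V'\to V$ is $(d-3)$-connected, so the cells can be attached inductively to $V'$ instead. This gives $Y\simeq Y_1\cup_{M_2}V_2$ with $V'\subset Y_1$. All of these spaces have fundamental group $\pi$, and the five lemma shows that $(Y_1,M_2)$ is a Poincar\'e pair.

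By Wall's $\pi$--$\pi$ theorem \cite[Theorem 3.3]{Wa}, the normal map $(V',M_2)\to(Y_1,M_2)$ is normally bordant to a homotopy equivalence of pairs $(V_1,M_1)\to(Y_1,M_2)$. Let $f$ be its restriction to the boundary. It is simple because $\mathrm{Wh}(\Sigma_3)=0$ \cite{Ol}.
\end{proof}

Let $K=K(\bff,d)$. Over a pair of points $(x,y)$ of a space, form the wedge of copies of $K$ indexed by the homotopy classes of paths from $x$ to $y$. Call a section of this bundle a \emph{separated class}. On $Y$, a separated class is the same as a $(\pi\times\pi)$-equivariant map
$$c\colon\tilde Y\times\tilde Y\longrightarrow\bigvee_{g\in\pi}K_g,$$
where $(g_1,g_2)$ carries $K_g$ identically to $K_{g_2gg_1^{-1}}$. Its components are classes $U_g\in H^d(\tilde Y\times\tilde Y;\bff)$.

A $d$-manifold has a standard separated class: collapse onto the diagonal, apply the Thom class, and use the summand of the short path. On $M\times\br$ we can take this class to be translation invariant. It is then given by a section $c_M$ over $M\times M\times D^1$, evaluated at $(x,y,t-t')$.

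\begin{lemma}
If the map $f$ of Lemma~\ref{patch} is $1$-diagonal, then $Y$ has a separated class with $U_g=a+b$ for every $g$. Here $a$ and $b$ are the generators pulled back from the two factors of $\tilde Y\times\tilde Y$.
\end{lemma}

\begin{proof}
The section $h^*c_{M_2}$ is supported on the tubular neighborhood of the diagonal. It represents the Thom class there, and it takes values in the summand of the short path, because the homotopy to $h$ is stationary on the diagonal. Hence $c_{M_1}$ is homotopic, relative to the boundary, to $(f\times f\times1)^*c_{M_2}$.

Use the model $Y=V_1\cup(M_1\times[0,3])\cup_fV_2$, with the evident height function $t\colon Y\to[0,3]$. Take $c(x,y)$ to be trivial when $|t(x)-t(y)|\ge1$. Otherwise put $\bar t=\frac12(t(x)+t(y))$, and define $c$ as follows.
\begin{itemize}
\item For $\bar t\le1$, use the standard class of the manifold $V_1\cup(M_1\times[0,3))$.
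\item For $\bar t\ge2$, use the pullback under $(f\times1)\cup1$ of the standard class of $(M_2\times(0,3])\cup V_2$.
\item For $1\le\bar t\le2$, use the homotopy above, with parameter $\bar t$.
\end{itemize}
We choose the standard classes to be translation invariant on the collars, so that these definitions agree where they meet.

Let $\tilde x$ lie over an interior point of $V_1$. On $\{\tilde x\}\times\tilde Y$ and on $\tilde Y\times\{\tilde x\}$, the class $U_g$ is the Thom class of a single point. Hence $U_g=a+b$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{example}]
Let $f$ be as in Lemma~\ref{patch}. By Theorem~\ref{config} it is enough to show that $f$ is not $1$-diagonal. Suppose that it is, and let $c$ be the separated class just constructed.

Let $\gamma\in\pi$ have order three, and let $T\in\pi$ have order two. The element $\iota=(T,T)$ is a free involution of $\tilde Y\times\tilde Y$. It interchanges the distinct summands $K_\gamma$ and $K_{\gamma^{-1}}$. Consider the Evens norm \cite{Ev}
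$$\mathcal N\colon H^d(\tilde Y\times\tilde Y;\bff)\longrightarrow H^{2d}\big((\tilde Y\times\tilde Y)/\iota;\bff\big).$$
The class $\mathcal N(U_\gamma)$ is the pullback of the external Steenrod square along the equivariant map
$$U_\gamma\wedge(U_\gamma\circ\iota)\colon\tilde Y\times\tilde Y\longrightarrow K\wedge K.$$
This map is constant, because $c$ takes values in the wedge. So $\mathcal N(U_\gamma)=0$.

On the other hand, the sum formula for the norm gives
$$\mathcal N(a+b)=\mathcal N(a)+\mathcal N(b)+\trf(a\cdot\iota^*b).$$
The first two terms are pulled back from $H^{2d}(\tilde Y/T;\bff)=0$. The last term is the transfer of the top class $ab$. It is nonzero, since by Poincar\'e duality the transfer is an isomorphism in the top degree. Thus $\mathcal N(U_\gamma)\ne0$, a contradiction.
\end{proof}

\end{document}
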